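\documentclass{amsart}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}

\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BA}{\mathbb B}
\newcommand{\Meq}{\mathbf M^{\mathrm{eq}}}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\AGL}{AGL}

\begin{document}

\title{Ramsey expansions of $\omega$-categorical $\omega$-stable structures}
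\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Leveled trees of bounded height are among the simplest $\omega$-categorical $\omega$-stable structures, and their Ramsey theory underlies a recent proof of the Ramsey theorems for trees and $C$-relations.
We prove that every $\omega$-categorical $\omega$-stable structure has an $\omega$-categorical Ramsey expansion.
In fact, all of these structures are interpretable in a single Ramsey structure, the naturally ordered atomless Boolean algebra.
The main step is to show that the Cantor set is a projective flow of the automorphism group of this algebra, and to deduce that affine covers split over it.
We also prove that no $\omega$-categorical Ramsey structure interprets a bilinear form of infinite rank.
Consequently, a smoothly approximable structure has finite Ramsey degrees if and only if it is $\omega$-stable.
\end{abstract}

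\maketitle
\tableofcontents

\section{Introduction}

For finite structures $\mb A,\mb B,\mb C$, write $\mb C\to(\mb B)^{\mb A}_{r,t}$ if, whenever the embeddings of $\mb A$ into $\mb C$ are colored with $r$ colors, there is a copy of $\mb B$ in $\mb C$ in which at most $t$ colors occur.
A class $\mc K$ has \emph{finite Ramsey degrees} if for each $\mb A\in\mc K$ there is $t$ such that, for all $\mb B\in\mc K$ and all $r$, some $\mb C\in\mc K$ satisfies this arrow.
It is a \emph{Ramsey class} if we can always take $t=1$.
Deciding which classes have these properties is the subject of Ne\v{s}et\v{r}il's classification program; see \cite{HK26}.
The age of an $\omega$-categorical structure has finite Ramsey degrees exactly when the structure has an $\omega$-categorical expansion whose age is a Ramsey class.

Lee \cite{Lee26} recently derived the Ramsey theorems for convexly ordered trees and $C$-relations from the partite construction.
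That argument first treats trees with named levels and a predecessor function.
If we bound the height of these trees and forget the order, their Fra\"iss\'e limit is $\omega$-categorical and $\omega$-stable.

This is the simplest case of a general picture.
By the work of Zilber and of Cherlin, Harrington and Lachlan \cite{Zil93,CHL85}, every $\omega$-categorical $\omega$-stable structure is built in finitely many levels.
The successors of a node form a finite set, a pure infinite set, or a projective or affine space over a finite field.
In contrast with a pure tree, the successor sets of different nodes may be tied together by systems of equations.
The class includes all totally categorical structures.

Do all such structures have Ramsey expansions?
There are counterexamples close by on two sides.
Evans, Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{EHN19} found an obstruction in sparse graphs, and it applies to Hrushovski's stable $\omega$-categorical pseudoplane.
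Brenner, Hubi\v{c}ka, Jahel and Ne\v{s}et\v{r}il \cite{BHJN26} found another in the symplectic space over $\F_2$.
That space is smoothly approximable, as every $\omega$-categorical $\omega$-stable structure is.
In this paper we show that the answer is nevertheless positive, and that among smoothly approximable structures $\omega$-stability is exactly the dividing line.

\subsection*{Main results and method}

Let $(\BA,<)$ be the Fra\"iss\'e limit of the finite naturally ordered Boolean algebras.
It is a Ramsey structure by the Graham--Rothschild theorem \cite{GR71}.

\begin{theorem}\label{thm:main}
Every countable $\omega$-categorical $\omega$-stable structure $\mb M$ is interpretable without parameters in $(\BA,<)$.
Consequently, $\mb M$ has an $\omega$-categorical Ramsey expansion, its age has finite Ramsey degrees, and the universal minimal flow of $\aut(\mb M)$ is metrizable.
\end{theorem}

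We construct an action of $H=\aut(\BA,<)$ on $\mb M$, one level at a time.
Finite levels are handled by the extreme amenability of $H$.
Pure sets and projective spaces are identified with standard ones living in $(\BA,<)$.
The standard vector space is the space of locally constant functions on the Stone space $\Omega$ of $\BA$.

The difficulty lies in the affine levels.
There we must choose an origin in each of infinitely many affine spaces, compatibly with all the equations between them.
The set of such choices is not compact, so extreme amenability does not apply to it.
The choice does become compact after evaluating at a single point of $\Omega$.
We show that the choices at the different points can be made continuously and equivariantly (Proposition \ref{prop:projective}), and this produces the origins.

Our second result is a general obstruction.

\begin{theorem}\label{thm:bilinear}
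Let $p$ be a prime.
If a structure has an $\omega$-categorical Ramsey expansion, then every bilinear map $V\times W\to\F_p$ interpretable in it with parameters has finite rank.
\end{theorem}

The two theorems combine with the structure theory of Cherlin and Hrushovski \cite{CH03} to give a dichotomy.

\begin{theorem}\label{thm:dichotomy}
The following are equivalent for a smoothly approximable structure $\mb M$.
\begin{enumerate}
\item The age of $\mb M$ has finite Ramsey degrees.
\item $\mb M$ is $\omega$-stable.
\item $\mb M$ is interpretable in $(\BA,<)$.
\end{enumerate}
\end{theorem}

\subsection*{Model-theoretic context and earlier work}

To our knowledge, the Ramsey conclusion of Theorem \ref{thm:main} was previously available only for special families.
These include vector and affine spaces over finite fields \cite{GLR72} and abelian groups of bounded exponent \cite{Voi80}.
The closest general result is Lachlan's theorem \cite{Lac87} that the $\omega$-categorical $\omega$-stable structures coordinatized by pure sets are interpretable in $(\mathbb Q,<)$.
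Theorem \ref{thm:main} removes the restriction on the geometries, with $(\BA,<)$ in place of $(\mathbb Q,<)$.
The analysis of $\omega$-stable structures by finite and affine covers, and the use of cocycles to study them, go back to Hrushovski \cite{Hru89}, Ahlbrandt and Ziegler \cite{AZ91}, and Hodges and Pillay \cite{HP94}.

Ivanov and Jaffrennou asked whether symplectic, orthogonal or unitary spaces over finite fields have finite Ramsey degrees; see \cite[Section 1]{BHJN26}.
The authors of \cite{BHJN26} give a negative answer for the symplectic space over $\F_2$ and for a pair of $\F_2$-spaces with a bilinear form.
They also announce an obstruction in odd characteristic.
The idea of lifting a parity to a count modulo higher prime powers is theirs.
We combine it with a fixed point argument and Parseval's identity, and obtain a negative answer for all of these spaces over all finite fields.

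\subsection*{Organization of the paper}

Section \ref{sec:pre} states the results we use from Ramsey theory and stability theory.
Section \ref{sec:split} proves the splitting results for group extensions, and uses no model theory beyond Fra\"iss\'e limits.
Section \ref{sec:geom} contains three lemmas on $\omega$-stable structures.
Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorems \ref{thm:bilinear} and \ref{thm:dichotomy} are proved in Section \ref{sec:bilinear}.
Section \ref{sec:discussion} lists some questions that we do not settle.

\section{Preliminaries}\label{sec:pre}

All structures and languages are countable.
A \emph{permutation group} is a topological group isomorphic to a closed subgroup of the symmetric group of a countable set.
Closed subgroups of permutation groups, and quotients by closed normal subgroups, are again permutation groups.
A continuous surjective homomorphism between permutation groups is open.

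\subsection{Ramsey expansions and the Kechris--Pestov--Todor\v{c}evi\'c correspondence}

A \emph{flow} of a topological group is a continuous action on a nonempty compact Hausdorff space.
The group is \emph{extremely amenable} if every flow has a fixed point.
When we speak of the age of an $\omega$-categorical structure, we first name all of its $\emptyset$-definable relations.

\begin{fact}\label{fact:KPT}\
\begin{enumerate}
\item \cite{KPT05} The automorphism group of a locally finite ultrahomogeneous structure is extremely amenable if and only if its age is a Ramsey class.
\item \cite{BPT13} In that case, the pointwise stabilizer of every finite set is also extremely amenable.
\item \cite{NVT13,Zuc16} For an $\omega$-categorical structure, having an $\omega$-categorical Ramsey expansion, having an age with finite Ramsey degrees, and having an automorphism group with metrizable universal minimal flow are equivalent.
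\end{enumerate}
\end{fact}

\subsection{The ordered atomless Boolean algebra}

List the atoms of a finite Boolean algebra as $a_0,\dots,a_{n-1}$.
The corresponding \emph{natural order} puts $x<y$ if the first atom below the symmetric difference of $x$ and $y$ is below $y$.
Embeddings of naturally ordered algebras are dual to \emph{rigid surjections}.
These are the surjections $f:n\to m$ with $\min f^{-1}(0)<\dots<\min f^{-1}(m-1)$.

\begin{fact}[\cite{GR71}]\label{fact:GR}
For all $k,m,r$ there is $n$ such that, for every $r$-coloring of the rigid surjections $n\to k$, there is a rigid surjection $g:n\to m$ for which $\{f\circ g: f:m\to k\text{ a rigid surjection}\}$ is monochromatic.
\end{fact}

The finite naturally ordered Boolean algebras thus form a Fra\"iss\'e class with the Ramsey property \cite{KPT05}.
Its limit $(\BA,<)$ is $\omega$-categorical, and $\BA$ is the countable atomless Boolean algebra.
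Throughout the paper,
\[
H=\aut(\BA,<),\qquad \Omega=\text{the Stone space of }\BA,\qquad V_q=C(\Omega,\F_q).
\]
Here $V_q$ is the space of locally constant functions from $\Omega$ to $\F_q$.
It has countably infinite dimension, and $H$ acts on it linearly by $(hv)(x)=v(h^{-1}x)$.

An \emph{$H$-set} is a countable set on which $H$ acts with open point stabilizers.
It is \emph{small} if it has finitely many orbits.
For example, $\BA$, $V_q$ and the projective space $\mathbb P(V_q)$ are small.

\begin{observation}\label{obs:Hsets}\
\begin{enumerate}
\item The product of two small $H$-sets is small.
A structure on a small $H$-set that is preserved by $H$ is interpretable in $(\BA,<)$ without parameters.
\item A surjective finite-to-one equivariant map $I\to Y$ of $H$-sets has an equivariant section.
\end{enumerate}
\end{observation}

\begin{proof}
(1) Each orbit of an $H$-set is a quotient of an orbit of tuples from $\BA$ by an invariant equivalence relation.
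Both statements now follow from the Ryll-Nardzewski theorem.

(2) The space of all sections is a product of nonempty finite sets.
It is an $H$-flow, so it has a fixed point.
\end{proof}

\subsection{$\omega$-stable structures}\label{subsec:stable}

In this subsection and in Sections \ref{sec:geom} and \ref{sec:main}, $\mb M$ is $\omega$-categorical and $\omega$-stable, and $G=\aut(\mb M)$.
We work in $\Meq$ and treat finite tuples as elements.
We write $G_A$ for the pointwise stabilizer of $A$, and \emph{independent} means independent in the sense of forking.

A subset of a sort is $c$-definable if and only if it is $G_c$-invariant.
Every transitive $G$-set with open stabilizers can be identified with an orbit in $\Meq$.
Types over algebraically closed sets are stationary.

\begin{definition}
A \emph{geometry} is a pair $(c,D)$, where $D$ is a $c$-definable strongly minimal set such that $D\cap\acl(c)=\emptyset$ and $D\cap\acl(cd)=\{d\}$ for all $d\in D$.
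Its \emph{closure} is the operator $A\mapsto D\cap\acl(cA)$.
We write $\Gamma(c,D)$ for the group induced on $D$ by $G_{\acl(c)}$.
\end{definition}

By strong minimality, $G_{\acl(c)}$ is transitive on the $n$-tuples from $D$ that are independent over $c$.
In particular, it is transitive on $D$.

\begin{fact}[\cite{CHL85,Zil93}; see also {\cite[Chapter 2]{Pil96}} and \cite{Hru89}]\label{fact:CHL}\
\begin{enumerate}
\item Morley rank is finite.
Any two algebraically closed sets $A,B\subseteq\Meq$ are independent over $A\cap B$.
\item If $a\notin\acl(c)$, then some $b\in\acl(ca)$ has Morley rank $1$ over $c$.
\item For every geometry $(c,D)$, the group $\Gamma(c,D)$ acting on $D$ is isomorphic to $\Sym(\omega)$ acting on $\omega$, to $\PGL(V)$ acting on $\mathbb P(V)$, or to $\AGL(V)$ acting on $V$.
Here $V$ has countably infinite dimension over a finite field.
The closure is the trivial, projective or affine closure, respectively.
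\end{enumerate}
\end{fact}

We call the geometry \emph{pure}, \emph{projective} or \emph{affine} accordingly, and \emph{modular} in the first two cases.
Two geometries are \emph{nonorthogonal} if, over some finite set containing their parameters, a nonalgebraic point of one is interalgebraic with a point of the other.

\begin{fact}[{\cite[Chapter 1]{Pil96}}]\label{fact:orth}
Nonorthogonality is an equivalence relation.
Let $A$ contain the parameters of all the geometries below.
\begin{enumerate}
\item If $D$ and $D'$ are nonorthogonal, then some finite tuples from $D$ and from $D'$ are dependent over $A$.
\item If every member of one family of geometries is orthogonal to every member of another, then the unions of the two families are independent over $A$.
\end{enumerate}
\end{fact}

An affine geometry $(c,D)$ has a group $T$ of \emph{translations} and a set $P=\mathbb P(T)$ of \emph{directions}.
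Both are $c$-definable sets of imaginaries.
The pair $(c,P)$ is a projective geometry nonorthogonal to $(c,D)$, and $T\subseteq\acl(cP)$.

We also use the fundamental theorem of projective geometry.
In infinite dimension, every closure-preserving bijection between projective spaces is induced by a semilinear bijection, which is unique up to a scalar.

\section{Splitting group extensions}\label{sec:split}

We begin with a standard argument for compact kernels.

\begin{lemma}\label{lem:compact}
Let $E\to L$ be a continuous surjective homomorphism of permutation groups with compact kernel $\Delta$.
If $L$ is extremely amenable, then there is a continuous homomorphism $L\to E$ that is a section.
\end{lemma}

\begin{proof}
Let $E$ be a closed subgroup of $\Sym(X)$, and let $\mc O$ be the compact space of linear orders on $X$.
Then $\mc O/\Delta$ is a flow of $E/\Delta\cong L$.
Choose an order whose $\Delta$-orbit is fixed, and let $E'$ be its stabilizer in $E$.
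Then $E'$ is closed and $E'\Delta=E$.

All orbits of $\Delta$ on $X$ are finite, so an element of $\Delta$ preserving a linear order is the identity.
Thus $E'\to L$ is a continuous bijective homomorphism, and hence a topological isomorphism.
\end{proof}

Extreme amenability says that every flow has an equivariant section over the one-point flow.
The next proposition says that the same is true over $\Omega$.

\begin{proposition}\label{prop:projective}
Let $Z$ be an $H$-flow, and let $\pi:Z\to\Omega$ be a continuous equivariant surjection.
Then $\pi$ has a continuous equivariant section.
\end{proposition}

\begin{proof}
Let $\mc K$ be the class of finite naturally ordered Boolean algebras with a distinguished ultrafilter.
A member is described by a pair $(k,i)$ with $i<k$.
Its embeddings into $(n,l)$ are dual to the rigid surjections $f:n\to k$ with $f(l)=i$.

We first show that $\mc K$ is a Ramsey class.
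Given $(k,i)$, $(m,j)$ and $r$, take $n$ from Fact \ref{fact:GR}, and consider a coloring of the embeddings of $(k,i)$ into $(n+1,n)$.
Give each rigid surjection $f:n\to k$ the color of $f\cup\{n\mapsto i\}$.
Let $g:n\to m$ be given by Fact \ref{fact:GR}, and put $g'=g\cup\{n\mapsto j\}$.
For every rigid surjection $f:m\to k$ with $f(j)=i$, we have
\[
f\circ g'=(f\circ g)\cup\{n\mapsto i\}.
\]
Hence all these maps have the same color.

The class $\mc K$ is hereditary.
It has joint embedding, since $(k,i)$ embeds into $(n+1,n)$ whenever $n\ge k$.
Being a Ramsey class, it therefore has amalgamation.
Every ultrafilter extends to any larger algebra, so the limit of $\mc K$ has the form $(\BA,<,x)$ with $x\in\Omega$.
By Fact \ref{fact:KPT}(1), the stabilizer $H_x$ is extremely amenable.

The orbit $Hx$ is dense in $\Omega$.
Indeed, for nonzero $a\in\BA$, the algebra generated by $a$, with an ultrafilter containing $a$, embeds into $(\BA,<,x)$.
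This embedding extends to an element of $H$.

Choose a point $z\in\pi^{-1}(x)$ fixed by $H_x$, and define $\sigma(hx)=hz$.
We claim that $\sigma$ is uniformly continuous on $Hx$.
Let $U$ be an entourage of $Z$.
By compactness, there is a finite subalgebra $A\subseteq\BA$ such that $(uw,w)\in U$ for all $u\in H_A$ and $w\in Z$.

Suppose that $hx$ and $h'x$ lie in the same atom of $A$.
Then $h^{-1}a\mapsto h'^{-1}a$, for $a\in A$, is an isomorphism between substructures of $(\BA,<,x)$.
Extend it to $k\in H_x$.
Now $u=h'kh^{-1}$ belongs to $H_A$, and $h'z=h'kz=u(hz)$.
Thus $(h'z,hz)\in U$, which proves the claim.

It follows that $\sigma$ extends continuously to $\Omega$.
The extension is an equivariant section because it is one on a dense invariant set.
\end{proof}

Let $Y$ be an $H$-set.
The group $H$ acts on $V_q^Y$ by $(hf)(y)=h(f(h^{-1}y))$.
With the product topology on $V_q^Y$, where $V_q$ is discrete, $V_q^Y\rtimes H$ is a permutation group.
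For finite $F\subseteq Y$, let $\pr_F$ be the projection to $V_q^F=C(\Omega,\F_q^F)$.

\begin{proposition}\label{prop:split}
Let $E$ be a closed subgroup of $V_q^Y\rtimes H$ that projects onto $H$, and let $E_0=E\cap V_q^Y$.
Suppose that for every finite $F\subseteq Y$ there is an additive subgroup $S_F\le\F_q^F$ such that $C(\Omega,S_F)$ is a subgroup of finite index in $\pr_F(E_0)$.
Then there is $s\in V_q^Y$ such that $(s-hs,h)\in E$ for all $h\in H$.
\end{proposition}

\begin{proof}
Let $W=\F_q^Y$, a compact group on which $H$ acts by permuting the coordinates.
We identify $V_q^Y$ with the group $C(\Omega,W)$ of continuous maps.

The group $C(\Omega,S')$ is infinite for every finite group $S'\neq0$.
Hence $S_F$ is uniquely determined by the hypothesis.
It follows that $S_{F'}$ projects onto $S_F$ whenever $F\subseteq F'$.
Since $E$ normalizes $E_0$, the group $E_0$ is $H$-invariant, and uniqueness also gives $S_{hF}=hS_F$.
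Therefore $S=\varprojlim S_F$ is a closed $H$-invariant subgroup of $W$ that projects onto every $S_F$.

Put $\Lambda=C(\Omega,S)$.
Then $\pr_F(\Lambda)=C(\Omega,S_F)$ for every $F$.
As $E_0$ is closed, $\Lambda\subseteq E_0$.
Moreover, $\Lambda$ is a closed normal subgroup of $E$.

The images of the groups $E_0\cap\ker(\pr_F)$ form a neighborhood basis of $0$ in $E_0/\Lambda$, and each has finite index by hypothesis.
Thus the abelian Polish group $E_0/\Lambda$ is totally bounded, and so compact.
By Lemma \ref{lem:compact}, the map $E/\Lambda\to H$ has a continuous homomorphic section.
Write it as $h\mapsto(f_h,h)\Lambda$.

The group $E$ acts continuously on $Z=\Omega\times W/S$ by
\[
(f,h)\cdot(x,w+S)=(hx,\ hw+f(hx)+S),
\]
and $\Lambda$ acts trivially.
Through the section, $Z$ becomes an $H$-flow over $\Omega$.
Proposition \ref{prop:projective} gives a continuous map $\bar s:\Omega\to W/S$ such that
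\[
\bar s(hx)=h\bar s(x)+f_h(hx)+S\qquad(h\in H,\ x\in\Omega).
\]

The quotient map $W\to W/S$ has a continuous additive section, because its dual is an embedding of discrete vector spaces over the prime field.
So $\bar s$ lifts to some $s\in C(\Omega,W)$.
The displayed identity says that $s-hs-f_h\in\Lambda$.
Since $(f_h,h)\in E$ and $\Lambda\subseteq E$, we obtain $(s-hs,h)\in E$.
\end{proof}

\section{Elementary maps and modular geometries}\label{sec:geom}

We return to the setting of Subsection \ref{subsec:stable}.
The first two lemmas are standard, and we include their short proofs.

\begin{lemma}\label{lem:extend}
Let $X\subseteq\Meq$ be $G_c$-invariant for some finite, possibly empty, tuple $c$ from $X$.
\begin{enumerate}
\item For every $a$, the type $\tp(a/X)$ is isolated by a formula over a finite subset of $X$.
\item If $A$ is finite, then every elementary map on $X\cup A$ that sends $X$ onto $X$ extends to an element of $G$.
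\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite $X_0\subseteq X$ containing $c$ such that $\tp(a/X_0)$ has the same Morley rank and degree as $\tp(a/X)$.
Then $\tp(a/X)$ is the only extension of $\tp(a/X_0)$ to $X$ of this rank.
Every $g\in G_{X_0}$ preserves $X$, so $\tp(ga/X)$ is also such an extension.
Thus $\tp(ga/X)=\tp(a/X)$, and the formula defining the orbit $G_{X_0}a$ isolates $\tp(a/X)$.
This proves (1), and (2) follows from it by back-and-forth.
\end{proof}

\begin{lemma}\label{lem:modular}
Let $(c,D)$ be a modular geometry.
\begin{enumerate}
\item Every $e\in\acl(cD)$ is interalgebraic over $c$ with a finite subset of $D$.
\item If $B$ is algebraically closed and $c\in B$, then $D$ is independent from $B$ over $\{c\}\cup(B\cap D)$.
\item If $(c,D')$ is modular and nonorthogonal to $(c,D)$, then interalgebraicity over $c$ defines a closure-preserving bijection between $D$ and $D'$.
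\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a finite closed $U\subseteq D$ with $e\in\acl(cU)$.
Let $U'$ be a conjugate of $U$ over $\acl(ce)$ that is independent from $U$ over $ce$.
Then $U\cap U'\subseteq\acl(ce)$.
By modularity, $U$ and $U'$ are independent over $\{c\}\cup(U\cap U')$.
Since $e\in\acl(cU)\cap\acl(cU')$, it is algebraic over this set.

(2) By Fact \ref{fact:CHL}(1), $D$ is independent from $B$ over $\acl(cD)\cap B$.
By (1), this intersection is algebraic over $\{c\}\cup(B\cap D)$.

(3) By Fact \ref{fact:orth}(1), the sets $D$ and $D'$ are dependent over $c$.
By (2), some $d\in D$ belongs to $\acl(cD')$.
By (1), $d$ is interalgebraic over $c$ with a finite subset of $D'$.
This subset has rank $1$, so it is a single point.
Since $G_c$ is transitive on $D$ and on $D'$, every point of either set has such a partner.
The partner is unique by the definition of a geometry, and interalgebraicity preserves closure.
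\end{proof}

\begin{definition}
Let $X\subseteq\Meq$ be $G$-invariant.
A \emph{good action} on $X$ is an action of $H$ by elementary permutations that makes each $G$-orbit in $X$ a small $H$-set.
\end{definition}

\begin{lemma}\label{lem:acl}
Every good action on $X$ extends to a good action on $\acl(X)$.
\end{lemma}

\begin{proof}
Let $E$ be the group of pairs $(h,\sigma)$, where $h\in H$ and $\sigma$ is an elementary permutation of $\acl(X)$ extending the action of $h$ on $X$.
This is a closed subgroup of $H\times\Sym(\acl(X))$.
It projects onto $H$ by Lemma \ref{lem:extend}(2).
The kernel has finite orbits, so it is compact.
Lemma \ref{lem:compact} therefore extends the action to $\acl(X)$, with open stabilizers.

Let $a$ be algebraic over a tuple $x$ from $X$.
The orbit $Gx$ is small by Observation \ref{obs:Hsets}(1).
The map $G(a,x)\to Gx$ is finite-to-one and $H$-equivariant.
Hence $G(a,x)$ is small, and so is $Ga$.
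\end{proof}

\section{Proof of the main theorem}\label{sec:main}

A \emph{chart} of a modular geometry $(c,D)$ is a closure-preserving bijection onto $D$ from a standard set.
The standard set is $\BA$, with the trivial closure, if the geometry is pure.
It is $\mathbb P(V_q)$ if the geometry is projective over $\F_q$.
The following definition records what we carry through the induction.

\begin{definition}\label{def:stage}
A \emph{stage} consists of a $G$-invariant algebraically closed set $N\subseteq\Meq$, a good action on $N$, and a $G$-invariant family $\mc P$ of modular geometries, subject to the following conditions.
\begin{enumerate}
\item The members of $\mc P$ are pairwise orthogonal, and they and their parameters are contained in $N$.
\item Each $P\in\mc P$ comes with a chart $\iota_P$, and $h\circ\iota_P=\iota_{hP}\circ h$ for all $h\in H$.
\item Every geometry $(e,Q)$ with $Q\subseteq\acl(eN)$ is nonorthogonal to a member of $\mc P$.
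\end{enumerate}
\end{definition}

Lemma \ref{lem:acl} with $X=\emptyset$ gives a stage on $\acl(\emptyset)$, with $\mc P=\emptyset$.
Note that if $(c,D)$ is a geometry and $c\in N$, then either $D\subseteq N$ or $D\cap N=\emptyset$, because $G_c$ is transitive on $D$.
We write $GD$ for the union of the conjugates of $D$.

\begin{observation}\label{obs:new}
Let $(c,D)$ be a geometry with $c\in N$, and let $N'=\acl(N\cup GD)$.
If $(e,Q)$ is a geometry with $Q\subseteq\acl(eN')$, then either $Q\subseteq\acl(eN)$, or $Q$ is nonorthogonal to a conjugate of $D$.
\end{observation}

\begin{proof}
Suppose that $d\in Q\setminus\acl(eN)$.
Choose $d_1,\dots,d_n\in GD$ with $d\in\acl(eNd_1\cdots d_n)$ and $n$ minimal.
Then $d$ and $d_n$ are nonalgebraic and interalgebraic over $eNd_1\cdots d_{n-1}$.
Hence the same holds over a finite subset containing the relevant parameters.
\end{proof}

\begin{proposition}\label{prop:modular step}
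Suppose that we have a stage on $N$, and that $(c,D)$ is a modular geometry with $c\in N$ and $D\cap N=\emptyset$.
Then there is a stage on $N'=\acl(N\cup GD)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:modular}(2), $D$ is independent from $N$ over $c$.
So the closure on $D$ over any set between $\{c\}$ and $N$ is the same as over $c$.
For $c'=gc$, write $D_{c'}=gD$.

\begin{claim}\label{claim:canonical}
We may assume that $D_{c'}$ and $D_{c''}$ are disjoint and orthogonal whenever $c'\ne c''$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:canonical}]
Nonorthogonality of $D_{c'}$ and $D_{c''}$ is a $G$-invariant equivalence relation on $Gc$.
Let $z\in N$ be the class of $c$.
On the pairs $(c',d')$ with $d'\in D_{c'}$, consider the $G$-invariant equivalence relation given by $\acl(Nd')=\acl(Nd'')$.
Let $D^*$ be the set of classes of those pairs for which $c'$ is in the class $z$.
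This set is $z$-definable.

By Lemma \ref{lem:modular}(3), applied over $cc'$, each element of $D^*$ is represented by exactly one pair of the form $(c,d)$.
Thus $D^*$ is in $c$-definable bijection with $D$.
It follows that $(z,D^*)$ is a geometry disjoint from $N$, and that it contains arbitrarily long tuples independent over $N$.

All tuples of a given length from $D^*$ that are independent over $z$ are conjugate under $G_z$.
Since $N$ is invariant, they are all independent over $N$.
So the closures on $D^*$ over $z$ and over $N$ agree, and $(z,D^*)$ is modular.

By construction, the conjugates of $D^*$ with distinct parameters are disjoint and orthogonal.
Also $\acl(N\cup GD^*)=N'$.
We replace $(c,D)$ by $(z,D^*)$.
\end{proof}

Put $Y=Gc$ and $\Gamma_y=\Gamma(y,D_y)$.

\begin{claim}\label{claim:product}
For any choice of $\gamma_y\in\Gamma_y$, $y\in Y$, the union of these maps and the identity on $N$ is elementary.
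\end{claim}

\begin{proof}[Proof of Claim \ref{claim:product}]
Let $d$ be a tuple from $D_y$.
The tuples $d$ and $\gamma_yd$ have the same type over $\acl(y)$, and both are independent from $N$ over $y$.
Hence they have the same type over $N$.
Tuples from distinct sets $D_y$ are jointly independent over $N$ by Fact \ref{fact:orth}(2).
The claim follows because types over $N$ are stationary.
\end{proof}

Let $I_y$ be the set of charts of $D_y$ modulo composition with $\Gamma_y$.
In the pure case, $I_y$ is a singleton.
In the projective case it is finite, since two charts differ by a projective linear map and a field automorphism.
The class of a chart is then determined by its restriction to one projective plane.

Thus $G$ acts on $\bigsqcup_yI_y$ with open stabilizers, and we may regard $I_y$ as a subset of $\acl(y)\subseteq N$.
By Observation \ref{obs:Hsets}(2), we can choose charts $\iota_y$ whose classes satisfy $h[\iota_y]=[\iota_{hy}]$ for all $h\in H$.

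Extend the action of $H$ to $N\cup GD$ by letting $h$ act on $D_y$ as $\iota_{hy}\circ h\circ\iota_y^{-1}$.
As an $H$-set, $GD$ is then the product of $Y$ and the standard set, so it is small.

To see that $h$ acts elementarily, use Lemma \ref{lem:extend}(2) to choose $g\in G$ agreeing with $h$ on $N$.
Then $g^{-1}h$ is the identity on $N$, and on $D_y$ it equals
\[
(g^{-1}\iota_{hy}\iota_y^{-1})\circ(\iota_y\,h\,\iota_y^{-1}).
\]
The first factor is in $\Gamma_y$ by the choice of the charts.
The second is in $\Gamma_y$ because $H$ acts linearly on $V_q$, or because $\Gamma_y$ is the full symmetric group.
So $h$ is elementary by Claim \ref{claim:product}.
Lemma \ref{lem:acl} extends the action to $N'$.

Finally, add the geometries $(y,D_y)$ with their charts $\iota_y$ to $\mc P$.
Each is orthogonal to the old members by Fact \ref{fact:orth}(1), since $D_y$ is independent from $N$ over $y$.
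Condition (2) of Definition \ref{def:stage} holds by construction, and condition (3) follows from Observation \ref{obs:new}.
\end{proof}

\begin{proposition}\label{prop:affine step}
Suppose that we have a stage on $N$, and that $(c,D)$ is an affine geometry with $c\in N$ and $D\cap N=\emptyset$.
Suppose also that its set of directions is contained in $N$.
Then there is a stage on $N'=\acl(N\cup GD)$.
\end{proposition}

\begin{proof}
Put $Y=Gc$.
For $y\in Y$, let $D_y$ be the corresponding conjugate of $D$, with translation group $T_y\subseteq N$ and set of directions $P_y\subseteq N$.
Replacing $D$ by $\{c\}\times D$, we may assume that the sets $D_y$ are disjoint.
Let $\F_q$ be the underlying field, and let $p$ be its characteristic.

We first introduce coordinates on the groups $T_y$.
By Definition \ref{def:stage}, exactly one member $P$ of $\mc P$ is nonorthogonal to $P_y$.
We call it the \emph{type} of $y$.
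Its parameter $z$ is fixed by $G_y$, so $z\in\acl(y)$.

The set $P\cap\acl(y)$ is finite and closed.
Remove it from $P$, and identify the points that are interalgebraic over $y$.
By Lemma \ref{lem:modular}(2), the result is a modular geometry over $y$, namely the quotient of $P$ by this closed set.
By Lemma \ref{lem:modular}(3), it is isomorphic to $P_y$ through interalgebraicity over $y$.

In particular, $P$ is projective over $\F_q$.
Let $U_y\le V_q$ be the finite subspace corresponding to $P\cap\acl(y)$ under $\iota_P$.
For $v\in V_q\setminus U_y$, let $\theta_y(v)$ be the point of $P_y$ that is interalgebraic with $\iota_P(\langle v\rangle)$ over $y$.
Then $\theta_y$ induces a closure-preserving bijection $\mathbb P(V_q/U_y)\to P_y$.

\begin{claim}\label{claim:coordinates}
There are semilinear surjections $\varphi_y:V_q\to T_y$ with kernel $U_y$ that induce $\theta_y$ and satisfy $h\circ\varphi_y=\varphi_{hy}\circ h$ for all $h\in H$ and $y\in Y$.
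\end{claim}

\begin{proof}[Proof of Claim \ref{claim:coordinates}]
Let $\Phi_y$ be the set of semilinear surjections $V_q\to T_y$ with kernel $U_y$ that induce $\theta_y$.
By the fundamental theorem of projective geometry, $\Phi_y$ has exactly $q-1$ elements, and each is determined by any one of its nonzero values.

The group $H$ acts elementarily on $N$, and the charts are equivariant.
Hence $\theta_{hy}(hv)=h\theta_y(v)$.
So $H$ acts on $\bigsqcup_y\Phi_y$ by $\varphi\mapsto h\circ\varphi\circ h^{-1}$, with open stabilizers.
Now apply Observation \ref{obs:Hsets}(2).
\end{proof}

The normal subgroup $G_N$ of $G$ fixes each $T_y$ pointwise.
Therefore it acts on each $D_y$ by translations.
For finite $F\subseteq Y$, let $K_F\le\prod_{y\in F}T_y$ be the group of tuples of translations induced by $G_N$, and put
\[
\Sigma_F=\{(v_y)_{y\in F}\in V_q^F:(\varphi_y(v_y))_{y\in F}\in K_F\}.
\]

\begin{claim}\label{claim:kernel}
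There is an additive subgroup $S_F\le\F_q^F$ such that $C(\Omega,S_F)$ is a subgroup of finite index in $\Sigma_F$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:kernel}]
Partition $F$ into sets $F_1,\dots,F_m$ according to type.
If $y$ and $y'$ have different types, then $D_y$ and $D_{y'}$ are orthogonal.
So the sets $\bigcup_{y\in F_i}D_y$ are jointly independent over $N$.
By stationarity and Lemma \ref{lem:extend}(2), $K_F=\prod_iK_{F_i}$.
Hence we may assume that all $y\in F$ have the same type $P$, with parameter $z$.

Choose a nonzero $t_y\in T_y$ for each $y\in F$, and let $b$ be the tuple of all $y$ and $t_y$.
Apply Lemma \ref{lem:extend} to $X=\acl(z)\cup P$.
By part (1), $\tp(b/X)$ is isolated over a finite set $X_0\subseteq X$.
By part (2), every element of $\Gamma(z,P)$ fixing $X_0\cap P$ pointwise is therefore induced by an element of $G_b$.

Write $V_q=V_p\otimes\F_q$, where tensor products are over $\F_p$.
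Choose a finite subspace $U\le V_p$ such that $U\otimes\F_q$ contains a $\varphi_y$-preimage of each $t_y$, and a vector representing each point of $\iota_P^{-1}(X_0\cap P)$.
Let $A\in\GL(V_p)$ fix $U$ pointwise, and extend $A$ linearly to $V_q$.
Then $\iota_P\circ A\circ\iota_P^{-1}$ is induced by some $g\in G_b$.

Since $g$ fixes $y$, we have $AU_y=U_y$ and $\theta_y(Av)=g\theta_y(v)$.
Thus the semilinear maps $\varphi_y\circ A$ and $g\circ\varphi_y$ differ by a scalar.
They agree on a preimage of $t_y$, so they are equal.
Moreover, $g$ fixes $F$ and normalizes $G_N$, so it preserves $K_F$.
We conclude that $\Sigma_F\le V_p\otimes\F_q^F$ is invariant under $A\otimes1$ for every such $A$.

Let $S_F=\{w\in\F_q^F:V_p\otimes w\subseteq\Sigma_F\}$.
Then $C(\Omega,S_F)=V_p\otimes S_F\subseteq\Sigma_F$.
Choose a basis $(e_i)_{i<\omega}$ of $V_p$ whose first $k$ elements form a basis of $U$, and let $v=\sum_ie_i\otimes w_i\in\Sigma_F$.

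Given $i\ge k$, choose $j\ge k$ with $j\neq i$.
Let $A$ send $e_i$ to $e_i+e_j$ and fix the other basis vectors.
Then $e_j\otimes w_i=(A\otimes1)v-v\in\Sigma_F$.
The pointwise stabilizer of $U$ is transitive on $V_p\setminus U$, and this set spans $V_p$.
Hence $w_i\in S_F$.
We have shown that
\[
V_p\otimes S_F\subseteq\Sigma_F\subseteq V_p\otimes S_F+U\otimes\F_q^F,
\]
and the last summand is finite.
\end{proof}

Now choose arbitrary points $o_y\in D_y$.
Let $(f,h)\in V_q^Y\rtimes H$ act on $N$ as $h$, and on $GD$ by
\[
o_y+t\ \longmapsto\ o_{hy}+ht+\varphi_{hy}(f(hy))\qquad(t\in T_y).
\]
By Claim \ref{claim:coordinates}, this is an action with open stabilizers.
Let $E$ be the closed subgroup consisting of the elements that act elementarily on $N\cup GD$.

Every $h\in H$ agrees on $N$ with some $g\in G$, and $g$ sends $o_y+t$ to $go_y+ht$.
Since the maps $\varphi_y$ are onto, $E$ projects onto $H$.
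By Lemma \ref{lem:extend}(2), the pair $(f,1)$ belongs to $E$ exactly when the translations $\varphi_y(f(y))$ are induced by a single element of $G_N$.
Hence $\pr_F(E\cap V_q^Y)=\Sigma_F$ for every finite $F$.

By Claim \ref{claim:kernel} and Proposition \ref{prop:split}, there is $s\in V_q^Y$ such that $(s-hs,h)\in E$ for all $h\in H$.
The homomorphism $h\mapsto(s-hs,h)$ extends the action on $N$ to an action on $N\cup GD$ by elementary maps.

Put $o'_y=o_y+\varphi_y(s(y))$.
Then $h$ sends $o'_y+t$ to $o'_{hy}+ht$.
So $GD$ is isomorphic, as an $H$-set, to $\{(y,t):y\in Y,\ t\in T_y\}$.
The latter is a finite union of $G$-orbits in $N$, so it is small.
The action is thus good, and Lemma \ref{lem:acl} extends it to $N'$.

We keep the same family $\mc P$ and the same charts.
Each $D_y$ is nonorthogonal to $P_y$, and hence to a member of $\mc P$.
So condition (3) of Definition \ref{def:stage} follows from Observation \ref{obs:new}.
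\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that we have a stage on $N$, and let $a\in M\setminus N$.
Choose $c\in N$ such that $a$ is independent from $N$ over $c$.
By Fact \ref{fact:CHL}(2), some $b\in\acl(ca)$ has rank $1$ over $c$.
Then $b$ is also independent from $N$ over $c$, so $b\notin N$.

After enlarging $c$ within $\acl(c)$, we may assume that $\tp(b/c)$ is stationary.
Its set of realizations is strongly minimal.
Dividing this set by interalgebraicity over $c$, we obtain a geometry $(c,D)$ with $D\cap N=\emptyset$ and $b\in\acl(cD)$.

If $(c,D)$ is modular, apply Proposition \ref{prop:modular step}.
If it is affine, first apply Proposition \ref{prop:modular step} to its set of directions, unless that set is already contained in $N$.
Then apply Proposition \ref{prop:affine step} to $D$, unless $D$ is already contained in the new stage.

In every case we obtain a stage on a set $N'\supseteq N$ containing $b$.
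Since $b\in\acl(Na)\setminus N$, the Morley rank of $a$ over $N'$ is smaller than its rank over $N$.
Morley rank is finite, and $G$ has finitely many orbits on $M$.
Therefore, starting from the stage on $\acl(\emptyset)$, we reach a stage containing $M$ after finitely many steps.

Now $H$ acts on $\mb M$ by automorphisms, and $M$ is a small $H$-set.
By Observation \ref{obs:Hsets}(1), $\mb M$ is interpretable in $(\BA,<)$ without parameters, and $H$ has finitely many orbits on each $M^n$.

Let $\mb M^+$ be the expansion of $\mb M$ by all of these orbits.
It is ultrahomogeneous and $\omega$-categorical.
Its automorphism group contains a dense continuous image of $H$, so it is extremely amenable.
The remaining assertions follow from Fact \ref{fact:KPT}.
\end{proof}

\section{Bilinear forms and smoothly approximable structures}\label{sec:bilinear}

Theorem \ref{thm:bilinear} follows from the next proposition and Fact \ref{fact:KPT}(1)--(2).
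We apply the proposition to the stabilizer of the parameters in the automorphism group of the Ramsey expansion.
The count of Fourier coefficients in the proof is a familiar argument about idempotent functions on finite abelian groups.

\begin{proposition}\label{prop:bilinear}
Let an extremely amenable group $L$ act linearly, with open stabilizers, on $\F_p$-vector spaces $V$ and $W$.
Suppose that $L$ has finitely many orbits on $V\times W$.
Then every $L$-invariant bilinear map $\beta:V\times W\to\F_p$ has finite rank.
\end{proposition}

\begin{proof}
Put $A=V\times W$.
Let $\zeta$ be a primitive $p$-th root of unity, let $R=\Z_p[\zeta]$, where $\Z_p$ is the ring of $p$-adic integers, and let $\pi=\zeta-1$.
Then $R$ is a compact discrete valuation ring with $R/\pi R=\F_p$, and $\zeta^k-1\equiv k\pi\pmod{\pi^2}$.

Let $\mc M\subseteq R^A$ be the closure, in the product topology, of the $R$-span of the characters $A\to\langle\zeta\rangle$.
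This is a compact ring under pointwise operations, and $L$ acts on it continuously.
Consider the closed invariant set
\[
Z=\{f\in\mc M:f(v,w)\equiv\pi^2\beta(v,w)\pmod{\pi^3}\text{ for all }(v,w)\in A\}.
\]

On any finite subspace $V_0\times W_0$, we can write $\beta(v,w)=\sum_i\lambda_i(v)\mu_i(w)$ with linear forms $\lambda_i$ on $V$ and $\mu_i$ on $W$.
The function
\[
\sum_i(\zeta^{\lambda_i(v)}-1)(\zeta^{\mu_i(w)}-1)
\]
belongs to $\mc M$ and satisfies the required congruence on $V_0\times W_0$.
By compactness, $Z$ is nonempty.
So $Z$ contains an $L$-invariant function $f$, which takes only finitely many values $r_1,\dots,r_n$.

Let $X_i=f^{-1}(r_i)$.
The function $\prod_{j\ne i}(f-r_j)$ lies in $\mc M$, and it is a nonzero constant multiple of the indicator function $1_{X_i}$.
Hence there is $m$ such that $p^m1_{X_i}\in\mc M$ for all $i$.

Fix $i$ and a finite subspace $A_0\le A$.
The $R$-span of the characters of $A_0$ is closed, so on $A_0$ we have $p^m1_{X_i}=\sum_\chi a_\chi\chi$ with $a_\chi\in R$.
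Fourier inversion gives
\[
a_\chi=\frac{p^m}{|A_0|}\sum_{a\in X_i\cap A_0}\chi(a)^{-1}.
\]
Thus $a_\chi\in R\cap\Z[\zeta][1/p]=\Z[\zeta]$.

We may now regard the coefficients as complex numbers.
Parseval's identity gives $\sum_\chi|a_\chi|^2\le p^{2m}$.
The displayed formula shows that the Galois conjugates of $a_\chi$ are the numbers $a_{\chi^k}$ with $0<k<p$.
A nonzero algebraic integer has a conjugate of absolute value at least $1$.
Therefore at most $(p-1)p^{2m}$ of the coefficients are nonzero.

Taking all $i$ together, we see that the restriction of $f$ to $A_0$ is invariant under translation by a subspace of codimension at most $d=n(p-1)p^{2m}$.
The same is true of $\beta$, since $f$ determines $\beta$.
The number $d$ does not depend on $A_0$.

Suppose that $\beta$ has infinite rank.
Choose $A_0=V_0\times W_0$ of dimension greater than $d$ on which $\beta$ is nondegenerate.
Then there is $(v_0,w_0)\in A_0\setminus\{0\}$ such that $\beta(v+v_0,w+w_0)=\beta(v,w)$ on $A_0$.
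Taking $v=w=0$ gives $\beta(v_0,w_0)=0$.
Hence $\beta(v_0,w)+\beta(v,w_0)=0$ for all $(v,w)\in A_0$.
By nondegeneracy, $v_0=0$ and $w_0=0$, a contradiction.
\end{proof}

An $\omega$-categorical structure $\mb M$ is \emph{smoothly approximable} if it is the union of a chain of finite subsets with the following property.
Any two tuples from one of these subsets that are conjugate under $\aut(\mb M)$ are conjugate under the setwise stabilizer of that subset.

Cherlin and Hrushovski \cite{CH03} proved that such a structure is coordinatized by a tree of finite height, whose infinite pieces are stably embedded classical geometries.
If only pure sets and pure projective and affine spaces occur, then counting types along the tree shows that the structure is $\omega$-stable.
Every other geometry in their list involves a nondegenerate form.
We use their theorem in the following form.

\begin{fact}[\cite{CH03}]\label{fact:CH}
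Let $\mb M$ be smoothly approximable and not $\omega$-stable.
Then there are infinite-dimensional vector spaces $V,W$ over a finite field, possibly equal, and a nondegenerate sesquilinear pairing $\beta$ between them, such that $\mb M$ interprets with parameters the projective spaces $\mathbb P(V)$ and $\mathbb P(W)$ together with the orthogonality relation of $\beta$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Theorem \ref{thm:main} gives (2)$\Rightarrow$(3).

Assume (3).
The stabilizer in $H$ of the parameters of the interpretation is extremely amenable, and it acts on $\mb M$ with finitely many orbits on each $M^n$.
So (1) follows as at the end of the proof of Theorem \ref{thm:main}.

Finally, suppose that (1) holds and (2) fails.
Take $V,W,\beta$ from Fact \ref{fact:CH}, over the field $\F_q$ of characteristic $p$.
By Fact \ref{fact:KPT}, there is an extremely amenable permutation group $L$ that acts on $\mathbb P(V)$ and $\mathbb P(W)$ with open stabilizers, preserves the projective structure and orthogonality, and has finitely many orbits on their product.

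The semilinear lifts of the elements of $L$ to $V$ and to $W$ form an extension of $L$ with finite kernel.
By Lemma \ref{lem:compact}, $L$ acts semilinearly on $V$ and $W$, with open stabilizers and finitely many orbits on $V\times W$.

An extremely amenable group has no nontrivial continuous homomorphism to a finite group.
Thus the action is linear.
A nondegenerate pairing is determined up to a scalar by its orthogonality relation, so $L$ multiplies $\beta$ by a continuous character with values in $\F_q^\times$.
This character is trivial for the same reason.

Hence $\operatorname{Tr}_{\F_q/\F_p}\circ\beta$ is an $L$-invariant $\F_p$-bilinear map of infinite rank.
This contradicts Proposition \ref{prop:bilinear}.
\end{proof}

\section{Discussion}\label{sec:discussion}

The only Ramsey-theoretic input to Theorem \ref{thm:main} is the Graham--Rothschild theorem.
In particular, the proof does not use the partite construction, and it does not answer the question in \cite{Lee26} about partite proofs for trees with fixed branch labels.

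The expansions we construct are usually far from minimal.
For instance, a pure set receives the whole structure of $(\BA,<)$, although a linear order suffices.

\begin{question}
Can the universal minimal flow of the automorphism group of an $\omega$-categorical $\omega$-stable structure be described explicitly from its coordinatization?
\end{question}

Theorem \ref{thm:dichotomy} settles the existence of Ramsey expansions for smoothly approximable structures.
Among stable $\omega$-categorical structures, Theorem \ref{thm:main} and \cite{EHN19} leave one direction open.

\begin{question}
Is every stable structure with an $\omega$-categorical Ramsey expansion $\omega$-stable?
\end{question}

Finally, the argument in \cite{Lee26} passes from leveled trees to dense trees by applying Ramsey's theorem to the levels.
Theorem \ref{thm:main} generalizes the leveled case, but we have no general version of this second step.
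The natural setting for one is the following.

\begin{question}
Does every NIP structure that is ultrahomogeneous in a finite relational language have an $\omega$-categorical Ramsey expansion?
\end{question}

\end{document}
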